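\documentclass[12pt,oneside,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb Z}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\pp}{\mathbb P}
\newcommand{\qq}{\mathbb Q}
\newcommand{\ee}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\spin}{\mathcal S}
\newcommand{\rev}{\mathcal C}
\newcommand{\En}{\mathcal E}
\newcommand{\One}{\mathbf 1}
\newcommand{\chain}{\mathfrak c}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
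\DeclareMathOperator{\sgn}{sgn}

\title{The Lifetime of a Superflow in the Infinite XY Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A superflow is a state in which the phase winds at a constant rate along one direction. It is protected by topology, and according to Iordanskii and to Langer and Fisher it decays through the nucleation of vortex rings. We prove the resulting law, up to logarithmic factors in the exponent, for the Langevin dynamics of the XY model on $\zz^d$, $d\ge3$, at any fixed low temperature. The longest time during which a translation invariant state can carry a small current $v$ is $\exp(v^{2-d+o(1)})$. In particular, the critical current of the three dimensional model at time $t$ is $(\log t)^{-1+o(1)}$. The upper bound holds at every temperature, and in two dimensions it shows that time averaged currents decay at least as fast as a power of time. For the lower bound we construct almost stationary flowing states. Their transfer operator is not self-adjoint, and the main step is to control the overlap of its left and right eigenfunctions.
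\end{abstract}
\maketitle

\section{Introduction}

The persistence of currents in a superfluid is one of the oldest examples of metastability caused by topology. Its accepted explanation goes back to Iordanskii \cite{Io} and to Langer and Fisher \cite{LF}. The flow is the gradient of a phase, and a phase can unwind only if a vortex crosses the flow. In three dimensions this requires a vortex ring whose radius is roughly the inverse of the velocity $v$. A flow should therefore survive for a time exponential in $1/v$ and then decay, so that the velocities observed after a time $t$ decrease logarithmically in $t$. A logarithmic decay was indeed measured in helium \cite{KHR}. In films, vortex pairs replace the rings and one expects a power law \cite{AHNS}.

The aim of this paper is to derive this picture from a microscopic model, in infinite volume and at a fixed temperature. We consider rotors $\theta=(\theta_x)_{x\in\zz^d}$ with values in $\spin=\rr/2\pi\zz$, the XY Hamiltonian
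\[
H(\theta)=-\sum_{x\sim y}\cos(\theta_x-\theta_y),
\]
and its Langevin dynamics at inverse temperature $\beta$. The current through the edge from $x$ to $y$ is $\sin(\theta_y-\theta_x)$.

To see which time scale to expect, start from the plane wave $\theta_x=vx_1$ with $v$ small. Let the phase slip by $2\pi$ across a $(d-1)$-dimensional disc of radius $\rho$ orthogonal to the flow. The boundary of the disc is a vortex, and it costs an energy of order $\rho^{d-2}\log\rho$. On the other hand, every line through the disc has lost one turn, which releases an energy of order $v\rho^{d-1}$. The gain takes over when $\rho$ is of order $v^{-1}|\log v|$, and the Arrhenius law suggests a lifetime $\tau$ with
\begin{equation}\label{eq:LF}
\log\tau\asymp\beta\,v^{2-d}\,|\log v|^{d-1}.
\end{equation}
We prove the upper bound in \eqref{eq:LF} for all $d\ge2$. For $d\ge3$ and $\beta$ large we prove a lower bound with the same powers of $v$ and $\beta$, but with a smaller power of the logarithm.

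The closest rigorous results concern the one dimensional ring. Cosco and Shapira \cite{CS} found the time scale on which the winding number of a periodic XY chain changes, when $\beta$ grows at least logarithmically with the length of the chain, and they raised the question of higher dimensions. Caputo, Ott and Shapira \cite{COS} studied the spectral gap of $O(N)$ chains, and Berglund, Medvedev and Simpson \cite{BMS} obtained Eyring--Kramers asymptotics for a ring of fixed length. In these works metastability appears in a finite system as the temperature tends to zero. The regime considered here corresponds instead to the theorems of Schonmann \cite{Sch} and of Schonmann and Shlosman \cite{SS} on the infinite Ising model in a vanishing field. Their proofs use monotonicity of the dynamics and exponential decay of correlations within a phase, and neither is available for the XY model. We are not aware of an earlier proof of either side of \eqref{eq:LF} in infinite volume, even up to logarithms.

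Our notion of a metastable state is in the spirit of Penrose and Lebowitz \cite{PL}: it is a homogeneous state which is almost invariant under the dynamics. We obtain it by adding to $H$ a small multiple of a winding number, measured at a scale $R$ slightly below $1/v$. A winding number is locally constant, so the added term exerts no force except where it is ill defined. Everything then depends on showing that such places are exponentially rare. At equilibrium this would follow from reflection positivity. However, a reflection reverses the flow, so the flowing state is not reflection positive in the direction of the flow, and its transfer operator is not self-adjoint. The quantity which is lost is the overlap of the left and right eigenfunctions. It is the cost of joining a state to its image under $\theta\mapsto-\theta$. We show in Proposition \ref{prop:reversal} that this cost is small for every state of low energy.

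\section{Model and notation}

Let $d\ge2$ and $\beta>0$. The rotors evolve according to
\begin{equation}\label{eq:ito}
\dd\theta_x(t)=-\sum_{y\sim x}\sin\big(\theta_x(t)-\theta_y(t)\big)\,\dd t+\sqrt{2/\beta}\,\dd B_x(t),\qquad x\in\zz^d,
\end{equation}
where the $B_x$ are independent standard Brownian motions. For any smooth, periodic, finite range interaction on $\spin^{\zz^d}$, the corresponding system has a unique strong solution, and every Gibbs measure is stationary for it \cite{HS}.

We write $S_x=e^{\ii\theta_x}$. Edges are oriented along the positive coordinate directions, and $\nabla_eu$ is the increment of $u$ along the edge $e$. For complex functions on edges we set $\scal{g}{g'}=\sum_e\Real(\bar g_eg'_e)$ and $\norm g^2=\scal gg$. We write $\norm g_U$ when only the edges inside $U$ are counted, and $u_U$ for the average of $u$ over $U$. For a field of angles $\psi$ let
\[
\En(\psi)=\sum_e(1-\cos\nabla_e\psi).
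\]
The addition formula for the cosine gives
\begin{equation}\label{eq:shift}
H(\theta\pm\psi)-H(\theta)\le\pm\sum_e\sin\nabla_e\psi\,\sin\nabla_e\theta+\En(\psi).
\end{equation}
On lattice sites, $|x|$ is the supremum norm. The positive constants $c,C$ depend only on $d$ and may change from line to line. The same is true of the thresholds $\beta_0,v_0,\ell_0$.

The \emph{current} at time $t$, for a translation invariant initial law $\nu$, is
\[
j_\nu(t)=\ee_\nu\sin\big(\theta_{e_1}(t)-\theta_0(t)\big).
\]
The \emph{lifetime} of a current $v>0$ is the longest time for which it can be sustained:
\[
\tau(v)=\sup\{t:\text{some translation invariant $\nu$ has $j_\nu(s)\ge v$ for all $s\le t$}\}.
\]

\begin{thm}\label{thm:main}
Let $d\ge3$, $\beta\ge\beta_0$ and $0<v\le v_0$. Then
\[
c\beta\,v^{2-d}\,|\log v|^{2-d}\le\log\tau(v)\le C\beta\,v^{2-d}\,|\log v|^{d-1}.
\]
\end{thm}

Thus the largest current that can survive until time $t$ is $(\log t)^{-1/(d-2)+o(1)}$.

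We begin with some estimates on the equilibrium model, which are collected in Section \ref{sec:eq}. In Section \ref{sec:lower} we use them to construct a state in which the current, and every other local observable, remains almost constant.

\begin{thm}\label{thm:lower}
Let $d\ge3$, $\beta\ge\beta_0$ and $0<v\le v_0$, and set
\[
t_v=\exp\big(c\beta\,(v|\log v|)^{2-d}\big).
\]
There is a translation invariant law $\nu$ such that $|j_\nu(t)-v|\le5/t_v$ for all $t\le t_v$. Moreover, the solution $\theta$ of \eqref{eq:ito} started from $\nu$ can be coupled with a stationary process $\tilde\theta$ so that $\tilde\theta(0)=\theta(0)$ and
\begin{equation}\label{eq:coupling}
\pp\Big(\sup_{t\le t_v}\,\max_{|x|\le t_v}|\theta_x(t)-\tilde\theta_x(t)|>1/t_v\Big)\le1/t_v.
\end{equation}
\end{thm}

In this state the phase of the coarse grained spin advances on average by an amount between $v/3$ and $Cv$ per unit length; see Proposition \ref{prop:state}. So $v$ is comparable to the velocity of the flow.

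Finally, in Section \ref{sec:upper} we bound the lifetime from above, by combining the dissipation of entropy with a path along which a vortex ring grows.

\begin{thm}\label{thm:upper}
Let $d\ge2$ and $\beta>0$, and let $\ell\ge\ell_0$ be an integer. For every translation invariant $\nu$ and every $t\ge\exp\big(C(1+\beta)\ell^{d-2}\log\ell\big)$,
\[
\frac1t\int_0^t|j_\nu(s)|\,\dd s\le C(1+\beta^{-1})\,\frac{\log\ell}{\ell}.
\]
\end{thm}

For $d=2$ this bounds the time average by $C(\beta)\,t^{-c/(1+\beta)}$.

Theorem \ref{thm:main} follows from the last two theorems. For its lower bound apply Theorem \ref{thm:lower} with $2v$. For its upper bound apply Theorem \ref{thm:upper} with $\ell=\lceil C'v^{-1}|\log v|\rceil$ and $C'$ large.

Both proofs use the finite speed of propagation, whose standard proof is recalled in Appendix \ref{sec:speed}.

\begin{lem}\label{lem:speed}
Suppose that, at all sites $|x|\le\rho$, two trajectories $\theta,\theta'$ have the same initial values and satisfy \eqref{eq:ito} up to time $t$ with the same Brownian motions. Then for every integer $n\ge30\,d\,t$ we have $|\theta_x(s)-\theta'_x(s)|\le e^{-n}$ for all $s\le t$ and $|x|\le\rho-n$.
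\end{lem}

\section{Some properties of equilibrium}\label{sec:eq}

In this section and the next, $d\ge3$ and $\beta\ge\beta_0\ge1$.

\subsection{The transfer operator}

Let $\Sigma=(\zz/L\zz)^{d-1}$, where $L$ is a power of two, much larger than all other lengths below. Consider the slab $V_m=\{0,\dots,m\}\times\Sigma$. We write $\theta^a\in\spin^\Sigma$ for the restriction of $\theta$ to the plane $x_1=a$. Let $H_m$ be the Hamiltonian of $V_m$, in which the edges inside the two boundary planes have weight $1/2$.

For a bounded function $F$ on $\spin^{V_m}$, define an operator $T^m[F]$ on the real space $L^2(\spin^\Sigma)$ by
\[
\scal{f}{T^m[F]f'}=Z^{-m}\int f(\theta^0)\,F(\theta)\,f'(\theta^m)\,e^{-\beta H_m(\theta)}\,\dd\theta .
\]
Then $T^m[1]$ is the $m$-th power of the transfer operator $T=T^1[1]$. We choose $Z$ so that $\norm T=1$. Note that $0\le F\le F'$ implies $\norm{T^m[F]}\le\norm{T^m[F']}$.

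The operator $T$ is self-adjoint. It is positive semidefinite, because $e^{\beta\cos}$ has positive Fourier coefficients. Its kernel is continuous and strictly positive. Hence it is of trace class and its top eigenvalue is simple, so that $\Tr T^m\to1$. It commutes with the reversal
\[
\rev f(\sigma)=f(-\sigma).
\]

Our input from equilibrium theory is the Gaussian domination of Fr\"ohlich, Simon and Spencer \cite{FSS}; see also \cite{Bis}. It states that the XY measure $\mu$ on a torus with even side lengths satisfies
\begin{equation}\label{eq:FSS}
\mu\big(e^{\beta\scal g{\nabla S}}\big)\le e^{\beta\norm g^2/2}
\end{equation}
for every complex function $g$ on the edges.

\begin{lem}\label{lem:GD}
For every complex function $g$ on the edges of $V_m$,
\[
\norm{T^m[e^{\beta\scal g{\nabla S}}]}\le e^{\beta\norm g^2}.
\]
\end{lem}

\begin{proof}
Call this operator $X$. We have $\norm X^{2p}\le\Tr(XX^*)^p=\Tr T^{2pm}\cdot\mu(e^{\beta\scal{g'}{\nabla S}})$, where $\mu$ is the XY measure on $(\zz/2pm\zz)\times\Sigma$ and $g'$ is a sum of $2p$ reflected copies of $g$. Each edge is used by at most two copies, so $\norm{g'}^2\le4p\norm g^2$. Apply \eqref{eq:FSS}, take the $2p$-th root and let $p\to\infty$.
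\end{proof}

Let $R\ge2$ be a power of two. A \emph{block} is a set $\Gamma=Ry+\{0,\dots,R\}^d$ with $y\in\zz^d$. The slab $V_R$ is the union of
\[
N=|\Sigma|R^{1-d}
\]
blocks, and each of its edges lies in at most $2^{d-1}$ of them. Let $m^-_\Gamma$ and $m^+_\Gamma$ be the averages of $S$ over the faces of $\Gamma$ on which $x_1$ is smallest and largest, respectively. Set
\[
w_\Gamma=m_\Gamma^+\,\overline{m_\Gamma^-}.
\]
The argument of $w_\Gamma$ is the increment of the coarse grained phase across $\Gamma$. We call $\Gamma$ \emph{bad} if $|w_\Gamma-1|>1/2$.

\begin{lem}\label{lem:blocks}
There is $c_1>0$, depending only on $d$, such that for all $\lambda\ge0$
\begin{align}
\Big\Vert T^R\Big[\exp\Big(\lambda\sum_{\Gamma\subset V_R}|m^+_\Gamma-m^-_\Gamma|\Big)\Big]\Big\Vert&\le\exp\big(CN(1+\lambda^2R^{2-d}/\beta)\big),\label{eq:increments}\\
\big\Vert T^R[\One_{\text{all blocks are bad}}]\big\Vert&\le\exp(-c_1\beta NR^{d-2}).\label{eq:allbad}
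\end{align}
\end{lem}

\begin{proof}
For $z\in\cc$ we have $e^{\lambda|z|}\le\sum_\omega e^{2\lambda\Real(\bar\omega z)}$, where $\omega$ runs over $\{\pm1,\pm\ii\}$. Also, $m_\Gamma^+-m_\Gamma^-$ is $(R+1)^{1-d}$ times the sum of $\nabla S$ over the edges of $\Gamma$ parallel to $e_1$. So the function in \eqref{eq:increments} is bounded by a sum of $4^N$ terms $e^{\beta\scal g{\nabla S}}$, each with $\norm g^2\le CN\lambda^2R^{2-d}/\beta^2$. Lemma \ref{lem:GD} gives \eqref{eq:increments}.

For \eqref{eq:allbad}, fix a block $\Gamma$, let $F$ be the union of its two faces, and let
\[
\vartheta=\frac1{|F|}\sum_{x\in F}|S_x-S_F|^2=1-|S_F|^2 .
\]
Since $|m^\pm_\Gamma-S_F|^2\le\vartheta$, we have $|w_\Gamma-1|\le2\sqrt\vartheta+\vartheta$. Thus $\vartheta\ge1/25$ if $\Gamma$ is bad.

Every $u:\Gamma\to\cc$ satisfies
\begin{equation}\label{eq:trace}
\max_{x\in F}|u_x-u_F|^2\le C\norm{\nabla u}_\Gamma^2,\qquad\sum_{x\in F}|u_x-u_F|^2\le CR\,\norm{\nabla u}^2_\Gamma .
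\end{equation}
The first inequality says that effective resistances in a cube are bounded when $d\ge3$. The second is the trace inequality combined with the Poincar\'e inequality. For $\xi\in\cc^F$, let $M\xi$ be the unique gradient field on $\Gamma$ such that
\[
\scal{M\xi}{\nabla u}=\sum_{x\in F}\Real\big(\bar\xi_x(u_x-u_F)\big)\qquad\text{for all }u .
\]
By \eqref{eq:trace}, $\Tr M^*M\le C|F|$ and $\norm M^2\le CR$. If $\xi$ is a standard Gaussian vector in $\cc^F=\rr^{2|F|}$, then for any $s>0$
\[
\One_{\Gamma\text{ is bad}}\le e^{-s^2|F|/50}\,e^{s^2|F|\vartheta/2}=e^{-s^2|F|/50}\,\ee_\xi\, e^{s\scal{M\xi}{\nabla S}} .
\]
Multiply these inequalities over the blocks, with independent vectors $\xi$, and apply Lemma \ref{lem:GD} inside the expectation. The norm in \eqref{eq:allbad} is then at most
\[
\Big(e^{-s^2|F|/50}\,\ee_\xi\exp\big(2^{d-1}s^2\norm{M\xi}^2/\beta\big)\Big)^N .
\]
Take $s^2=c\beta/R$, with $c$ so small that $2^{d-1}s^2\norm M^2/\beta\le1/4$. The Gaussian expectation is then at most $\exp(Cs^2|F|/\beta)$, which is at most $\exp(s^2|F|/100)$ for $\beta\ge\beta_0$. Since $|F|\ge R^{d-1}$, this proves \eqref{eq:allbad}.
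\end{proof}

The next proposition is the main estimate of the paper. It says that a state of low energy can be joined to its reversal at a small cost per unit area. Nothing is assumed about the state apart from its energy.

\begin{proposition}\label{prop:reversal}
Let $D=2^k$ with $k\ge1$ and $L\ge4D$. Let $f$ be a positive continuous function on $\spin^\Sigma$ with $\norm f=1$, and define $b\ge0$ by $\scal f{T^{5D}f}=e^{-b}$. Then
\[
\scal f{T^{5D}\rev f}\ge\exp\big(-Ck\,(b+\beta|\Sigma|/D)\big).
\]
\end{proposition}

\subsection{Proof of Proposition \ref{prop:reversal}}

Let $\qq$ be the probability measure on $\spin^{V_{5D}}$ given by $\qq(F)=e^b\scal f{T^{5D}[F]f}$. By Lemma \ref{lem:GD},
\begin{equation}\label{eq:GDQ}
\qq\big(e^{\beta\scal g{\nabla S}}\big)\le e^{b+\beta\norm g^2}.
\end{equation}
A \emph{crossing} is a nearest neighbor path in $V_{5D}$ from the plane $x_1=0$ to the plane $x_1=5D$. Our goal is to make $\sin\theta$ change sign along every crossing, with not too small a probability. The last plane can then be reversed by flipping clusters. We will make $\sin\theta$ mostly positive in the layer $U_+$ and mostly negative in the layer $U_-$, where
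\[
U_+=\{D,\dots,2D-1\}\times\Sigma,\qquad U_-=\{3D,\dots,4D-1\}\times\Sigma .
\]
Under $\qq$ these layers may contain defects of all sizes. The first step is to describe the defects that matter by one deterministic function of small energy.

\begin{lem}\label{lem:approx}
There are an event $G$ and a function $u:V_{5D-1}\to\cc$ with $|u|\le1$ such that
\[
\qq(G)\ge e^{-b-C|\Sigma|/D},\qquad\beta\norm{\nabla u}^2\le C(b+\beta|\Sigma|/D),
\]
and with the following property. For $\theta\in G$, every crossing contains a site of $U_+$ and a site of $U_-$ at which $|S_x-u_x|\le1/4$.
\end{lem}

\begin{proof}
Throughout the proof, functions and gradients live on $V=V_{5D-1}$.

\emph{Cubes and chains.} For $0\le n\le k$, the \emph{cubes of level $n$} are those of the dyadic partition of $V$ into cubes with $2^n$ sites per side. A cube of level $k+1$ is any cube with $2D$ sites per side that is a union of cubes of level $k$; such cubes may overlap. Each cube $Q$ of level $n\ge1$ has $2^d$ children $Q'$ of level $n-1$. By the Poincar\'e inequality,
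\begin{equation}\label{eq:poincare}
|\phi_{Q'}-\phi_Q|^2\le C_P\,2^{-n(d-2)}\norm{\nabla\phi}_Q^2\qquad\text{for all }\phi:V\to\cc .
\end{equation}
Put $a_n=1/(10n^2)$. We call $Q$ \emph{irregular for $\phi$} if $|\phi_{Q'}-\phi_Q|\ge a_n$ for some child $Q'$.

A \emph{chain} $\chain$ is a sequence $Q_1,\dots,Q_p$ of pairwise disjoint cubes, of levels $n_1,\dots,n_p\ge1$, such that consecutive cubes are joined by an edge and $\sum_i2^{n_i}\ge D$. In addition each $Q_i$ is marked with a child $Q'_i$ and a number $\omega_i\in\{\pm1,\pm\ii\}$. Define
\[
W(\chain)=\sum_ia_{n_i}^2\,2^{n_i(d-2)},\qquad
\Psi_\chain(\phi)=\sum_ia_{n_i}2^{n_i(d-2)}\Real\big(\bar\omega_i(\phi_{Q_i'}-\phi_{Q_i})\big).
\]
If all the $Q_i$ are irregular for $\phi$, the marks can be chosen so that $\Psi_\chain(\phi)\ge W(\chain)/2$.

Since the cubes are disjoint, \eqref{eq:poincare} and the Cauchy--Schwarz inequality give $\Psi_\chain(\phi)^2\le C_PW(\chain)\norm{\nabla\phi}^2$. Let $\gamma=1/(2C_P)$. Then there is a function $h_\chain$ on $V$ such that
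\begin{equation}\label{eq:riesz}
\scal{\nabla h_\chain}{\nabla\phi}=\gamma\Psi_\chain(\phi)\ \text{ for all }\phi,\qquad\norm{\nabla h_\chain}^2\le\gamma W(\chain)/2 .
\end{equation}

Next we count chains. Let $\alpha=\beta\gamma/32$. As $d\ge3$,
\[
W(\chain)\ge\sum_i\frac{2^{n_i}}{100\,n_i^4}\ge\frac D{100\,(k+1)^4}.
\]
Once the levels are fixed, there are at most $C|V|$ choices for the first marked cube, and at most $C2^{n_id}$ choices for the marked cube that follows $Q_i$. Hence, if $\beta_0$ is large enough,
\[
\sum_\chain e^{-\alpha W(\chain)}\le|V|\,e^{-\frac{\alpha D}{200(k+1)^4}}\sum_{p\ge1}\Big(C\sum_{n\ge1}2^{nd}e^{-\frac{\alpha2^n}{200n^4}}\Big)^p\le\frac{|V|}{D^2}=\frac{5|\Sigma|}D,
\]
and every term on the left is at most $1/2$. For a finite multiset of chains, let $W$ denote the sum of their weights. Summing over all multisets,
\begin{equation}\label{eq:count}
\sum e^{-\alpha W}=\prod_\chain\big(1-e^{-\alpha W(\chain)}\big)^{-1}\le e^{10|\Sigma|/D}.
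\end{equation}

\emph{A greedy approximation.} Given $\theta$, start from $h=0$. As long as some chain has $\Psi_\chain(S-h)\ge W(\chain)/2$, select the first such chain in a fixed order and replace $h$ by $h+h_\chain$. By \eqref{eq:riesz}, this step increases
\[
\Phi(h)=\scal{\nabla h}{\nabla S}-\tfrac12\norm{\nabla h}^2
\]
by $\gamma\Psi_\chain(S-h)-\frac12\norm{\nabla h_\chain}^2\ge\gamma W(\chain)/4$. Since $\Phi\le\frac12\norm{\nabla S}^2$, the procedure stops. At that point
\begin{equation}\label{eq:greedy}
\scal{\nabla h}{\nabla S}\ge\tfrac12\norm{\nabla h}^2+\gamma W/4,
\end{equation}
where $W$ is the weight of the multiset of selected chains. Moreover, no chain consists only of cubes that are irregular for $S-h$.

\emph{The event $G$.} Partition the unit disc into a bounded number of cells of diameter at most $1/100$. Partition the configurations according to the multiset of selected chains, and according to the cells containing $S_Q$ for all cubes $Q$ of level $k$. There are at most $5|\Sigma|/D$ such cubes. By \eqref{eq:count}, the sum of $e^{-\alpha W}$ over the parts is at most $e^s$, where $s=C|\Sigma|/D$. Therefore some part $G$ satisfies
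\[
\qq(G)\ge e^{-s-\alpha W}\ge e^{-s-\beta E/32},\qquad\text{where }E=\norm{\nabla h}^2+\gamma W .
\]
On $G$ the function $h$ is fixed. With $g=\nabla h/4$, inequality \eqref{eq:greedy} reads $\scal g{\nabla S}\ge\norm g^2+E/16$. So \eqref{eq:GDQ} gives $\qq(G)\le e^{b-\beta E/16}$. Comparing the two bounds on $\qq(G)$, we find
\begin{equation}\label{eq:energyh}
\beta E\le32(b+s),\qquad\qq(G)\ge e^{-b-2s}.
\end{equation}

\emph{The function $u$.} Fix one configuration $\theta^*\in G$, with spins $S^*$. Let $\phi^*(y)$ be the average of $S^*-h$ over the cube of level $k$ containing $y$. A single cube of level $k+1$ is a chain, so no such cube is irregular for $S^*-h$. Consequently
\[
|\phi^*(y)-\phi^*(x)|\le2a_{k+1}\le1/20\qquad\text{whenever }|x-y|\le D.
\]
Let $\tilde\phi(x)$ be the average of $\phi^*$ over $\{y\in V:|y-x|\le D\}$. Then $|\tilde\phi-\phi^*|\le1/20$ and $|\nabla\tilde\phi|\le C/D$. Let $u$ be the nearest point projection of $h+\tilde\phi$ onto the closed unit disc. The projection is a contraction, so the bound on $\norm{\nabla u}$ follows from \eqref{eq:energyh}.

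Now let $\theta\in G$. Suppose that $x$ lies in no cube of level at most $k$ that is irregular for $S-h$. Telescoping over the cubes containing $x$,
\[
|S_x-u_x|\le|(S-h)_x-\tilde\phi(x)|\le\sum_{n\ge1}a_n+\frac1{100}+\frac1{20}<\frac14 .
\]
Every crossing contains a path inside $U_+$ that joins the two extreme planes of $U_+$. If this path contained no such site $x$, it would be covered by the maximal irregular cubes of level at most $k$. These cubes are disjoint. List them in the order in which the path visits them and erase loops. The remaining cubes meet all $D$ planes of $U_+$, so they form a chain of irregular cubes, which is impossible. The same argument applies to $U_-$.
\end{proof}

The second step turns $u$ into a rotation of the spins. Since $u$ may have vortices, we normalize it from a random center. This averaging device is due to Hardt, Kinderlehrer and Lin \cite{HKL}.

\begin{lem}\label{lem:rotation}
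There is $\psi:V_{5D}\to\spin$, vanishing on the two boundary planes, such that $\beta\En(\psi)\le Ck(b+\beta|\Sigma|/D)$ and such that, for $\theta\in G$, the function $\sin(\theta+\psi)$ takes both signs along every crossing.
\end{lem}

\begin{proof}
Let $\eta$ be the function of $x_1$ which equals $\pm1$ on $U_\pm$, vanishes for $x_1=0$ and for $x_1\ge5D-1$, and is interpolated linearly in between. Put $z=\ii\eta\bar u+1-|\eta|$. Then $|z|\le1$, $z=1$ on the boundary planes, and $\norm{\nabla z}^2\le2\norm{\nabla u}^2+C|\Sigma|/D$.

Let $\zeta$ be uniform in the disc $|\zeta|\le1/8$, and define
\[
\psi_x=\arg(z_x-\zeta)-\arg(1-\zeta).
\]
For an edge $xy$ with $\delta=|z_x-z_y|$ we have $1-\cos(\psi_x-\psi_y)\le2\min(1,\delta^2/|z_x-\zeta|^2)$. The average of this bound over $\zeta$ is at most
\[
C\delta^2\log(4/\delta)\le Ck\,(\delta^2+D^{-2}).
\]
Summing over the edges, we see that some $\zeta$ gives the required bound on $\En(\psi)$.

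If $x\in U_\pm$ and $|S_x-u_x|\le1/4$, then $z_x-\zeta$ is within distance $3/8$ of $\pm\ii\bar S_x$. So $\theta_x+\psi_x$ differs from $\pm\pi/2$ by at most $\arcsin\frac38+\arcsin\frac18<\frac\pi2$. Every crossing contains such a site in each of the two layers.
\end{proof}

\noindent\textbf{Conclusion of the proof of Proposition \ref{prop:reversal}.}
We first estimate the cost of the rotation by using it in both directions, as in \cite{Pf}. As in \eqref{eq:shift}, $H_{5D}(\theta+\psi)+H_{5D}(\theta-\psi)-2H_{5D}(\theta)\le2\En(\psi)$. Since $\psi$ vanishes on the boundary planes, the density $\varrho$ of $\qq$ satisfies
\[
\varrho(\theta)\le e^{\beta\En(\psi)}\sqrt{\varrho(\theta+\psi)\varrho(\theta-\psi)} .
\]
Integrating over $G$ and using the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:rotated}
\qq(G+\psi)\ge\qq(G)^2\,e^{-2\beta\En(\psi)}.
\end{equation}

Next we flip clusters of the embedded Ising model, as in \cite{Wo}. Fix $\cos\theta_x$ for all $x$, and let $\xi_x$ be the sign of $\sin\theta_x$. As a function of $\xi$, the weight $e^{-\beta H_{5D}}$ is proportional to
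\[
\prod_{xy}e^{J_{xy}\xi_x\xi_y}=\prod_{xy}\big(e^{-J_{xy}}+2\sinh(J_{xy})\One_{\xi_x=\xi_y}\big),\qquad\text{with }J_{xy}\ge0 .
\]
Expanding the product gives a sum over the sets of edges $\mathsf E$ such that $\xi$ is constant on each connected component of $\mathsf E$. The weight of $\mathsf E$ is nonnegative and does not depend on $\xi$. If $\theta\in G+\psi$, none of these sets contains a crossing.

For a set $\mathsf E$ containing no crossing, reverse $\xi$ on all components, isolated sites included, that meet the plane $x_1=5D$. This is an involution on the admissible signs. It fixes $\theta^0$ and replaces $\theta^{5D}$ by $-\theta^{5D}$. So the sets without a crossing contribute the same amount to $\scal f{T^{5D}f}$ and to $\scal f{T^{5D}\rev f}$. It follows that
\[
\scal f{T^{5D}\rev f}\ge\scal f{T^{5D}[\One_{G+\psi}]f}=e^{-b}\,\qq(G+\psi).
\]
Together with \eqref{eq:rotated} and Lemmas \ref{lem:approx} and \ref{lem:rotation}, this proves the proposition.
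\qed

\section{Lower bound}\label{sec:lower}

In this section we prove Theorem \ref{thm:lower}. Let $\delta>0$ be a small constant, depending only on $d$, to be fixed below. Let $R$ be the largest power of two with
\[
R\le\frac{\delta}{v|\log v|},\qquad\text{and put}\qquad\lambda=\beta vR^{d-1}.
\]

Fix a smooth function $q:\cc\to\rr$ such that $q(\bar w)=-q(w)$, and $q(w)=\arg w$ in a neighborhood of the disc $|w-1|\le3/4$. Let $p_\Gamma=q(w_\Gamma)$. The sum of the $p_\Gamma$ along a row of blocks measures the winding of the coarse grained phase. Our state will be a Gibbs measure at inverse temperature $\beta$ for
\[
\tilde H=H-\frac\lambda\beta\sum_\Gamma p_\Gamma .
\]
The topology enters through the following observation:
\begin{equation}\label{eq:null}
\partial_x\tilde H=\partial_xH\quad\text{if }|w_\Gamma-1|\le3/4\text{ for all blocks $\Gamma$ containing $x$}.
\end{equation}
Indeed, each face orthogonal to $e_1$ is shared by two blocks. Under the assumption, the argument of its average spin enters the two terms $p_\Gamma$ with opposite signs.

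Let $P=\sum_{\Gamma\subset V_R}p_\Gamma$ and $A_s=T^R[e^{sP}]$. The transfer operator of $\tilde H$ is $A=A_\lambda$. Both the exchange of the two faces and the map $\theta\mapsto-\theta$ change the sign of $p_\Gamma$. Hence
\[
A^*=A_{-\lambda}=\rev A\rev .
\]
We have $|p_\Gamma|\le C|\Imag w_\Gamma|\le C|m_\Gamma^+-m^-_\Gamma|$. Also $\lambda^2R^{2-d}/\beta=\beta v^2R^d\ge1$ for $v\le v_0$, since $d\ge3$. So \eqref{eq:increments} gives
\begin{equation}\label{eq:kappa}
\norm{A_{\pm\lambda}},\ \norm{A_{2\lambda}}\le e^\kappa,\qquad\kappa=C\beta v^2R\,|\Sigma| .
\end{equation}

The kernel of $A$ is continuous and strictly positive. By the Perron--Frobenius--Jentzsch theorem, its spectral radius $\Lambda$ is a simple and strictly dominant eigenvalue. It has a positive continuous eigenfunction $r$, which we normalize by $\norm r=1$. By uniqueness, $r$ is invariant under a common rotation of all the rotors and under translations by multiples of $R$. The left eigenfunction is $r^*=\rev r$.

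If $\Omega$ is the normalized top eigenfunction of $T$, the Cauchy--Schwarz inequality gives, for every $K\ge1$,
\[
1=\scal\Omega{T^{KR}\Omega}^2\le\scal\Omega{A_\lambda^K\Omega}\scal\Omega{A_{-\lambda}^K\Omega}=\scal\Omega{A^K\Omega}^2 .
\]
Therefore $1\le\Lambda\le e^\kappa$.

\begin{lem}\label{lem:overlap}
We have $\scal{r^*}r\ge\exp(-C\beta|\Sigma|\,v|\log v|)$, with $C$ independent of $\delta$.
\end{lem}

\begin{proof}
Let $D$ be the power of two in $[1/v,2/v)$, and let $K=5D/R$. Then $K$ is an integer and $K\kappa\le C\beta v|\Sigma|$. By the Cauchy--Schwarz inequality and \eqref{eq:kappa},
\[
1\le\Lambda^2=\scal r{Ar}^2\le\scal r{T^Rr}\scal r{A_{2\lambda}r}\le e^\kappa\scal r{T^Rr}.
\]
As $T$ is positive semidefinite, Jensen's inequality yields $\scal r{T^{5D}r}\ge\scal r{T^Rr}^K\ge e^{-K\kappa}$. Proposition \ref{prop:reversal}, applied with $f=r$ and $b\le K\kappa$, now shows that
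\[
\scal{r^*}{T^{5D}r}\ge\exp(-C\beta|\Sigma|\,v|\log v|).
\]
On the other hand,
\[
\scal{r^*}{T^{5D}r}^2\le\scal{r^*}{A_\lambda^Kr}\scal{r^*}{A_{-\lambda}^Kr}\le e^{2K\kappa}\scal{r^*}r .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:state}
Let $\varepsilon=\exp(-c_1\beta R^{d-2}/4)$. If $\delta$ is small enough, then $\tilde H$ has a Gibbs measure $\hat\nu$ on $\spin^{\zz^d}$, invariant under translations by $R\zz^d$, such that:
\begin{enumerate}[label=(\roman*)]
\item $\hat\nu(\Gamma\text{ is bad})\le\varepsilon$;
\item the average of $\hat\nu\big(\sin(\theta_{x+e_1}-\theta_x)\big)$ over $x\in\{0,\dots,R-1\}^d$ differs from $v$ by at most $C\varepsilon v$;
\item $vR/3\le\hat\nu(p_\Gamma)\le CvR$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the measure with density proportional to $e^{-\beta\tilde H}$ on the slab $\{-KR,\dots,KR\}\times\Sigma$, with half weights in the boundary planes. As $K\to\infty$ it converges to a measure $\nu_L$ on $\spin^{\zz\times\Sigma}$, which is invariant under translations by multiples of $R$. For a function $F$ on $\spin^{V_{KR}}$,
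\begin{equation}\label{eq:nuL}
\nu_L(F)=\frac{\scal{r^*}{T^{KR}[Fe^{\lambda P_K}]\,r}}{\Lambda^K\scal{r^*}r},\qquad P_K=\sum_{\Gamma\subset V_{KR}}p_\Gamma .
\end{equation}
We prove the three statements for $\nu_L$. They then pass to any subsequential limit $\hat\nu$ as $L\to\infty$, because the event in (i) is open and the functions in (ii) and (iii) are continuous. Such a limit is a Gibbs measure for $\tilde H$.

(i) Fix $i\ge2$ and $a\in R\zz$. Given the rotors on the two hyperplanes $x_i=a$ and $x_i=a+L/2$, the two halves of a finite slab are independent, and their laws are mirror images. So these measures, and their limit $\nu_L$, are reflection positive for all such reflections. The event that a block is bad is invariant under the transverse reflections of the block. In this situation the chessboard estimate (\cite{FILS}, \cite[Theorem 5.8]{Bis}), used only in the $d-1$ transverse directions, states that
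\[
\nu_L(\Gamma\text{ is bad})^N\le\nu_L(\text{all blocks of $V_R$ are bad}).
\]
By \eqref{eq:nuL}, the Cauchy--Schwarz inequality and $\Lambda\ge1$, the right hand side is at most
\[
\frac{\norm{A_{2\lambda}}^{1/2}\,\norm{T^R[\One_{\text{all blocks are bad}}]}^{1/2}}{\scal{r^*}r}
\le\exp\Big(C\beta|\Sigma|\,v|\log v|-\frac{c_1}2\beta NR^{d-2}\Big).
\]
Here we used \eqref{eq:allbad}, \eqref{eq:kappa} and Lemma \ref{lem:overlap}. Since $|\Sigma|\,v|\log v|\le\delta NR^{d-2}$, statement (i) holds as soon as $C\delta\le c_1/4$.

(ii) Fix $0\le a<R$. In the integral defining $\scal{r^*}{Ar}$, rotate all the rotors with $x_1>a$ by an angle $\alpha$. The value of the integral does not change, and neither does $r$. Differentiating at $\alpha=0$,
\[
\beta\sum_{x:\,x_1=a}\nu_L\big(\sin(\theta_{x+e_1}-\theta_x)\big)=\lambda\sum_{\Gamma\subset V_R}\nu_L\Big(\partial_\alpha q(e^{\ii\alpha}w_\Gamma)\big|_{\alpha=0}\Big).
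\]
The derivative on the right is bounded, and it equals $1$ unless $\Gamma$ is bad. As $\lambda N=\beta v|\Sigma|$, statement (ii) follows from (i).

(iii) Let $\bar p=\nu_L(p_\Gamma)$. By \eqref{eq:nuL} and Jensen's inequality,
\[
e^{K\kappa}\ge\scal{r^*}{A_{2\lambda}^Kr}\ge\scal{r^*}r\,e^{K\lambda N\bar p}.
\]
Letting $K\to\infty$ gives $\bar p\le\kappa/(\lambda N)=CvR$. For the other bound, substitute $\theta_x-vx_1$ for $\theta_x$ in the integral $\scal{r^*}{T^{KR}r}\le1$. This gives
\[
1\ge\scal{r^*}r\;\nu_L\Big(\exp\Big(-\lambda P_K+\beta\sum_{e}\big[\cos(\nabla_e\theta-v)-\cos\nabla_e\theta\big]\Big)\Big),
\]
where $e$ runs over the edges of $V_{KR}$ parallel to $e_1$. Apply Jensen's inequality and (ii), and let $K\to\infty$. We obtain
\[
\lambda N\bar p\ge\beta R|\Sigma|\big((1-C\varepsilon)\,v\sin v-(1-\cos v)\big)\ge\beta R|\Sigma|\,v^2/3 .\qedhere
\]
\end{proof}

\noindent\textbf{Conclusion of the proof of Theorem \ref{thm:lower}.}
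Choose the constant in the definition of $t_v$ so small that $\varepsilon\le t_v^{-2d-6}$. Let $\tilde\theta$ solve
\[
\dd\tilde\theta_x=-\partial_x\tilde H(\tilde\theta)\,\dd t+\sqrt{2/\beta}\,\dd B_x
\]
with initial law $\hat\nu$. This process is stationary. Its drift is bounded by $C$, because $|\partial_xp_\Gamma|\le CR^{1-d}$. Let $\theta$ solve \eqref{eq:ito} with the same initial configuration and the same noise.

Fix a smooth function $\chi:\cc\to[0,1]$ which vanishes for $|w-1|\le1/2$ and equals $1$ for $|w-1|\ge3/4$. The function $\varphi=\chi(w_\Gamma)$ satisfies
\[
\varphi+\sum_x\big(|\partial_x\varphi|+|\partial_x^2\varphi|\big)\le C\,\One_{\Gamma\text{ is bad}} .
\]
It\^o's formula, stationarity and Doob's inequality therefore give
\[
\ee\sup_{t\le t_v}\varphi(\tilde\theta(t))\le\varepsilon+Ct_v\varepsilon+C\sqrt{t_v\varepsilon}\le Ct_v\sqrt\varepsilon .
\]

Let $n=\lceil30\,d\,t_v\rceil$ and $\rho=n+2t_v$. Take a union bound over the blocks meeting $\{|x|\le\rho\}$. Outside an event of probability $Ct_v^{d+1}\sqrt\varepsilon\le1/t_v$, all these blocks satisfy $|w_\Gamma-1|\le3/4$ for $\tilde\theta$ up to time $t_v$. In that case, by \eqref{eq:null}, $\tilde\theta$ satisfies the original equation \eqref{eq:ito} at all sites $|x|\le\rho$. Lemma \ref{lem:speed} then gives $|\theta_x(t)-\tilde\theta_x(t)|\le1/t_v$ for all $|x|\le2t_v$ and $t\le t_v$.

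Finally, translate both processes by an independent vector, uniform in $\{0,\dots,R-1\}^d$. The new initial law $\nu$ is translation invariant, and \eqref{eq:coupling} holds because $R\le t_v$. From \eqref{eq:coupling} we get $|j_\nu(t)-j_\nu(0)|\le4/t_v$ for $t\le t_v$. From Proposition \ref{prop:state}(ii) we get $|j_\nu(0)-v|\le1/t_v$.
\qed

\section{Upper bound}\label{sec:upper}

\subsection{Proof of the decay of the current (Theorem \ref{thm:upper})}

In this section $d\ge2$ and $\beta>0$. We work on the torus $(\zz/L\zz)^d$ with $L\ge8\ell$, and $\mu$ denotes its XY measure. Put
\[
\Delta=C_0(1+\beta)\,\ell^{d-2}\log\ell,
\]
where $C_0$ is a large constant depending only on $d$. The following lemma, proved in Section \ref{sec:paths}, says that a state which carries a current must dissipate.

\begin{lem}\label{lem:dissipation}
Let $\ell\ge\ell_0$. Let $\nu=g^2\mu$ be a translation invariant probability measure, with $g$ smooth and positive, and let $I=\mu\big((\partial_0g)^2\big)$. Then
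\[
\big|\nu\big(\sin(\theta_{e_1}-\theta_0)\big)\big|\le C(1+\beta^{-1})\frac{\log\ell}\ell+e^{5\Delta}I .
\]
\end{lem}

The total dissipation is bounded by the usual free energy argument \cite{HS}. Run the dynamics on the torus from a translation invariant law, and let $g_s^2\mu$ be its law at time $s>0$.

We first bound the entropy at time $1$. By Girsanov's theorem, the law at time $1$ has entropy at most $\beta d^2L^d$ relative to that of the process without drift. The latter law has density at most $e^{C(1+\beta)L^d}$ with respect to $\mu$. So the entropy of $g_1^2\mu$ relative to $\mu$ is at most $C(1+\beta)L^d$. The derivative of this relative entropy at time $s$ is $-4\beta^{-1}L^dI(s)$, where $I(s)=\mu((\partial_0g_s)^2)$. Hence
\[
\int_1^\infty I(s)\,\dd s\le C\beta(1+\beta)\le e^\Delta .
\]
By Lemma \ref{lem:dissipation}, the current $j$ on the torus satisfies
\[
\frac1t\int_0^t|j(s)|\,\dd s\le C(1+\beta^{-1})\frac{\log\ell}\ell+\frac{1+e^{6\Delta}}t .
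\]
The last term is at most $1/\ell$ when $t\ge e^{7\Delta}$. This proves the theorem on the torus, uniformly in $L$.

Given a translation invariant $\nu$ on $\spin^{\zz^d}$, restrict it to a box of side $L$, view the box as a torus, and average over the translations of the torus. By Lemma \ref{lem:speed}, the current at time $s$ for this initial law converges to $j_\nu(s)$ as $L\to\infty$. Dominated convergence finishes the proof.
\qed

\subsection{Proof of Lemma \ref{lem:dissipation}}\label{sec:paths}

We start by constructing a growing vortex ring. For $x=(x_1,x')$ and $0\le\rho\le\ell$, write $y=x_1-1/2$ and $a=(\rho-|x'|)_+$. Define
\[
\psi_\rho(x)=\pi\sgn(y)\,\big(1-|y|/a\big)_+,
\]
with $\psi_\rho(x)=0$ when $a=0$. Then $\psi_0=0$, and $\psi_\rho$ is supported in $\{|x|\le\ell\}$. Since $|y|\ge1/2$, the map $\rho\mapsto\psi_\rho(x)$ is $2\pi$-Lipschitz.

\begin{proposition}\label{prop:ring}
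For $\ell\ge\ell_0$:
\begin{enumerate}
\item $\En(\psi_\rho)\le C\ell^{d-2}\log\ell$ for all $\rho\le\ell$;
\item the sum of $\sin\nabla_e\psi_\ell$ over the edges parallel to $e_i$ is at most $-c\ell^{d-1}$ for $i=1$, and it vanishes for $i\ge2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider a line parallel to $e_1$ on which $a\ge2$. The increment of $\psi_\rho$ from $y=-1/2$ to $y=1/2$ is $2\pi-\pi/a$. All other increments along the line lie in $[-\pi/a,0]$. Modulo $2\pi$, the increments thus lie in $[-\pi/a,0]$ and add up to $-2\pi$. Since $\sin s\le2s/\pi$ on $[-\pi/2,0]$, the sum of their sines is at most $-4$.

The increments towards the neighboring lines are at most $2\pi/a$ in absolute value, and at most $Ca$ edges touching the line have a nonzero increment. So the line contributes at most $C/a$ to $\En(\psi_\rho)$. A line with $0<a<2$ contributes at most $C$ in absolute value, both to the energy and to the sum of sines.

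There are at most $C\ell^{d-2}$ lines with a given value of $|x'|\le\ell$. Summing over the lines proves the first claim, and the second claim for $i=1$. For $i\ge2$ the sum vanishes because $\psi_\ell$ is even in $x_i$.
\end{proof}

We know nothing about the fluctuations of the current under $\nu$, so the energy along this path could be very large. The remedy is to stop the ring as soon as it feels a large current of either sign, and to orient it accordingly.

\begin{proof}[Proof of Lemma \ref{lem:dissipation}]
Let
\[
X_\rho(\theta)=\beta\sum_e\sin\nabla_e\psi_\rho\,\sin\nabla_e\theta .
\]
By \eqref{eq:shift} and Proposition \ref{prop:ring}, for $C_0$ large,
\begin{equation}\label{eq:path}
\beta H(\theta\pm\psi_\rho)-\beta H(\theta)\le\pm X_\rho(\theta)+\Delta .
\end{equation}
Let $\rho_n=n\ell^{-d}$ for $0\le n\le\ell^{d+1}$. Between two consecutive values $\rho_n$, the function $X_\rho$ varies by at most $C\beta\le\Delta$. The event $\{|X_\ell|\ge2\Delta\}$ is covered by the events
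\[
E_{n,\pm}=\big\{|X_{\rho_i}|<2\Delta\text{ for all }i<n,\quad\pm X_{\rho_n}\le-2\Delta\big\},\qquad1\le n\le\ell^{d+1}.
\]
Write $\mu(\theta)$ for the density of $\mu$. On $E_{n,\pm}$ we have $|X_\rho|\le3\Delta$ for $\rho\le\rho_n$. So \eqref{eq:path} gives, on this event,
\[
\mu(\theta)\le e^{4\Delta}\mu(\theta\pm\psi_\rho)\ \text{ for }\rho\le\rho_n,\qquad\mu(\theta)\le e^{-\Delta}\mu(\theta\pm\psi_{\rho_n}).
\]
Following $g$ along the path and using the Cauchy--Schwarz inequality,
\[
g(\theta)^2\le2g(\theta\pm\psi_{\rho_n})^2+C\ell^{d+1}\int_0^{\rho_n}\sum_{|x|\le\ell}\big(\partial_xg(\theta\pm\psi_\rho)\big)^2\,\dd\rho .
\]
Integrate this over $E_{n,\pm}$ with respect to $\mu$. Shifts preserve the Lebesgue measure, and $\mu((\partial_xg)^2)=I$ for every $x$. Therefore
\[
\nu(E_{n,\pm})\le2e^{-\Delta}+C\ell^{2d+2}e^{4\Delta}I .
\]

Let $j=\nu(\sin(\theta_{e_1}-\theta_0))$. By translation invariance and Proposition \ref{prop:ring}, $|\nu(X_\ell)|\ge c\beta\ell^{d-1}|j|$. Since $|X_\ell|\le C\beta\ell^d$, we conclude that
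\[
c\beta\ell^{d-1}|j|\le2\Delta+C\beta\ell^{2d+1}\big(e^{-\Delta}+\ell^{2d+2}e^{4\Delta}I\big).
\]
As $e^\Delta\ge\ell^{C_0}$, the lemma follows for $C_0\ge3d+5$ and $\ell\ge\ell_0$.
\end{proof}

\section{Concluding remarks and further questions}

Theorem \ref{thm:main} gives a precise meaning to both halves of the classical picture. No translation invariant flow lasts forever, so the critical velocity is zero in the strict sense. Yet in three dimensions the flow that can be sustained until time $t$ is as large as $(\log t)^{-1+o(1)}$. In contrast with the chain of \cite{CS}, the temperature is fixed here. The barrier diverges because the critical vortex ring becomes large.

The two bounds of Theorem \ref{thm:main} differ by a power of $|\log v|$, and we expect the upper one to be correct. Our lower bound loses logarithms in two places. First, a block can become bad through a spin wave, so \eqref{eq:allbad} does not see the logarithmic energy of a vortex. Second, the cost $\beta v|\log v|$ per unit area in Lemma \ref{lem:overlap} forces $R$ to be smaller than the critical radius by a factor $|\log v|^2$.

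The upper bound applies to all translation invariant initial laws, while the lower bound concerns a state that is already thermalized in the presence of the flow. It is natural to ask whether a flow prepared more crudely relaxes to such a state before any large vortex is created.

\begin{conjecture}
Let $d\ge3$ and let $\beta$ be large. Start the dynamics from $\theta_x=vx_1+\alpha$, with $\alpha$ uniform in $\spin$. Then the first time $\tau$ at which the current falls below $v/2$ satisfies \eqref{eq:LF} as $v\to0$.
\end{conjecture}

We also expect Theorem \ref{thm:lower} to hold in the whole ordered phase, with constants depending on $\beta$. The assumption $\beta\ge\beta_0$ was needed only for \eqref{eq:allbad} and for counting chains in Lemma \ref{lem:approx}.

In two dimensions, Theorem \ref{thm:upper} gives $\tau(v)\le v^{-C\beta}$ for $\beta\ge1$ and $v$ small, in agreement with the power law predicted in \cite{AHNS}. We have not proved a matching lower bound. The average spin over a large face tends to zero in the Kosterlitz--Thouless phase, so the coarse grained winding would have to be defined by pairing vortices at all scales. It would be very interesting to do this, and to relate the exponent to the spin stiffness.

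\appendix

\section{Proof of Lemma \ref{lem:speed}}\label{sec:speed}

For $|x|\le\rho$ the noise cancels in $\theta_x-\theta'_x$. So this difference has a real, absolutely continuous lift starting at $0$. Let $M_n(s)$ be the maximum of its absolute value over $|x|\le\rho-n$. Since the sine is bounded by $1$ and is $1$-Lipschitz,
\[
M_0(s)\le4d\,s,\qquad M_{n+1}(s)\le4d\int_0^sM_n(s')\,\dd s' .
\]
By induction,
\[
M_n(s)\le\frac{(4d\,s)^{n+1}}{(n+1)!}\le\Big(\frac{4e\,d\,s}{n+1}\Big)^{n+1}.
\]
For $s\le t$ and $n\ge30\,d\,t$ this is at most $e^{-n}$, because $4e^2<30$.
\qed

\begin{thebibliography}{99}

\bibitem{AHNS}
V.~Ambegaokar, B.~I. Halperin, D.~R. Nelson and E.~D. Siggia.
Dynamics of superfluid films.
\emph{Phys. Rev. B} 21:1806--1826, 1980.

\bibitem{BMS}
N.~Berglund, G.~S. Medvedev and G.~Simpson.
Metastability in the stochastic nearest-neighbor Kuramoto model of coupled phase oscillators.
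arXiv:2412.15136.

\bibitem{Bis}
M.~Biskup.
Reflection positivity and phase transitions in lattice spin models.
In \emph{Methods of Contemporary Mathematical Statistical Physics}, Lecture Notes in Math. 1970, pages 1--86. Springer, 2009.

\bibitem{COS}
P.~Caputo, S.~Ott and A.~Shapira.
Relaxation time and topology in 1D $O(N)$ models.
arXiv:2407.12610.

\bibitem{CS}
C.~Cosco and A.~Shapira.
Topologically induced metastability in periodic XY chain.
arXiv:2001.07950.

\bibitem{FILS}
J.~Fr\"ohlich, R.~Israel, E.~H. Lieb and B.~Simon.
Phase transitions and reflection positivity. I. General theory and long range lattice models.
\emph{Comm. Math. Phys.} 62:1--34, 1978.

\bibitem{FSS}
J.~Fr\"ohlich, B.~Simon and T.~Spencer.
Infrared bounds, phase transitions and continuous symmetry breaking.
\emph{Comm. Math. Phys.} 50:79--95, 1976.

\bibitem{HKL}
R.~Hardt, D.~Kinderlehrer and F.-H. Lin.
Existence and partial regularity of static liquid crystal configurations.
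\emph{Comm. Math. Phys.} 105:547--570, 1986.

\bibitem{HS}
R.~Holley and D.~Stroock.
Diffusions on an infinite dimensional torus.
\emph{J. Funct. Anal.} 42:29--63, 1981.

\bibitem{Io}
S.~V. Iordanskii.
Vortex ring formation in a superfluid.
\emph{Sov. Phys. JETP} 21:467--471, 1965.

\bibitem{KHR}
G.~Kukich, R.~P. Henkel and J.~D. Reppy.
Decay of superfluid ``persistent'' currents.
\emph{Phys. Rev. Lett.} 21:197--200, 1968.

\bibitem{LF}
J.~S. Langer and M.~E. Fisher.
Intrinsic critical velocity of a superfluid.
\emph{Phys. Rev. Lett.} 19:560--563, 1967.

\bibitem{PL}
O.~Penrose and J.~L. Lebowitz.
Rigorous treatment of metastable states in the van der Waals--Maxwell theory.
\emph{J. Stat. Phys.} 3:211--236, 1971.

\bibitem{Pf}
C.-E. Pfister.
On the symmetry of the Gibbs states in two dimensional lattice systems.
\emph{Comm. Math. Phys.} 79:181--188, 1981.

\bibitem{Sch}
R.~H. Schonmann.
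Slow droplet-driven relaxation of stochastic Ising models in the vicinity of the phase coexistence region.
\emph{Comm. Math. Phys.} 161:1--49, 1994.

\bibitem{SS}
R.~H. Schonmann and S.~B. Shlosman.
Wulff droplets and the metastable relaxation of kinetic Ising models.
\emph{Comm. Math. Phys.} 194:389--462, 1998.

\bibitem{Wo}
U.~Wolff.
Collective Monte Carlo updating for spin systems.
\emph{Phys. Rev. Lett.} 62:361--364, 1989.

\end{thebibliography}

\end{document}
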